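\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\font\tencyr=wncyr10
\def\sha{\text{\tencyr X}}
\def\F{{\mathbb F}} \def\Q{{\mathbb Q}} \def\Z{{\mathbb Z}}
\def\EE{{\mathbb E}} \def\PP{{\mathbb P}}
\def\cO{{\mathcal O}} \def\cA{{\mathcal A}} \def\cB{{\mathcal B}}
\def\cE{{\mathcal E}} \def\cI{{\mathcal I}} \def\cL{{\mathcal L}}
\def\cS{{\mathcal S}} \def\fq{{\mathfrak q}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
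\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\Nm}{N}
\let\lar\longrightarrow \let\iso\cong
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}
\title{Ranks of elliptic curves in almost all radical extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Goldfeld's conjecture \cite{Gol} predicts that in almost all quadratic fields the rank of an elliptic curve $E/\Q$ grows as little as the root number allows: by one if the root number changes, and not at all otherwise. Smith \cite{Sm1,Sm2} proved this for the $2^\infty$-Selmer rank, and a proof for the analytic rank has recently been announced \cite{OA}.

Much less is known about the fields $\Q(\sqrt[p]{m})$ with $p$ an odd prime. Here the root numbers are not evenly distributed \cite{VD}. T.~Dokchitser \cite{TD} showed that every elliptic curve gains rank in infinitely many pure cubic extensions. For $X_1(11)$ he also showed that an anomalous prime factor of $m$ forces either the rank or $\sha[3]$ to grow, and left open which of the two does. Almost every $m$ has such a factor, so this is a question about the typical extension. We answer it by proving the analogue of Goldfeld's conjecture for Selmer ranks in radical extensions of any odd prime degree.

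Write $\rk$ for the Mordell--Weil rank and $\rk_p$ for the corank of the $p^\infty$-Selmer group. For an abelian variety $A$ over a number field $K$ and a class $m\in K^*/K^{*p}$, put
$$
r(m)=\rk_p(A/K(\sqrt[p]m))-\rk_p(A/K),\qquad \|m\|=\prod_\ell(\Nm\ell)^{e_\ell},
$$
where $0\le e_\ell<p$ and $e_\ell\equiv\ord_\ell m\pmod p$. The number of classes with $\|m\|\le X$ has order of magnitude $X$. For $K=\Q$ they are the $p$-th power free positive integers up to $X$.

\begin{theorem}\label{main}
Let $p$ be an odd prime, $K$ a number field with $[K(\mu_p):K]=p-1$, and $A/K$ a principally polarised abelian variety. Assume that
\begin{itemize}
\item[(H)] the image of $\Gal(\bar K/K(\mu_p))$ in $\Aut A[p]$ is absolutely irreducible and contains $-1$.
\end{itemize}
Then for $100\%$ of the classes $m\in K^*/K^{*p}$, ordered by $\|m\|$,
$$
\rk(A/K(\sqrt[p]m))-\rk(A/K)\>\le\> r(m)\>\le\>1 .
$$
More precisely, the sum of $r(m)$ over the classes with $\|m\|\le X$ and $r(m)\ge2$ is $o(X)$.
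\end{theorem}

For elliptic curves the condition on $-1$ is automatic, since an absolutely irreducible subgroup of $\SL_2(\F_p)$ has even order. In particular (H) holds when the mod $p$ representation is surjective, and hence for all large $p$ if the curve has no complex multiplication \cite{Ser}. Over $\Q$, the root number then decides between $r(m)=0$ and $r(m)=1$; see Corollary \ref{cor}.

The first inequality in the theorem holds for every $m$, because the corank of $\sha[p^\infty]$ cannot drop in a finite extension. For the rest we follow Smith in varying several prime factors of $m$ at once. We bound $r(m)$ by the corank of a square matrix over $\Z_p[\mu_p]$, typically of size $O(\log\log X)$. When $h$ suitable primes vary, the $h$-th digit of this matrix is a sum of symbols in $h+2$ primes, up to terms each of which omits one of the primes. The Cauchy--Schwarz inequality removes these terms, and the Chebotarev theorem shows that the symbol oscillates. The saving is large enough to sum over all matrices of this size. So we need no bound for the first Selmer group, which is in general unbounded (Remark \ref{unbounded}). The proof takes six steps.

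\step{Step 1. Selmer groups.}
Put $F=K(\mu_p)$, $\Delta=\Gal(F/K)$, $W=A[p]$ and $L=F(W)$, and let $\omega:\Delta\to\Z_p^*$ be the Teichm\"uller character. Let $\iota\in\Gal(L/F)$ be the element that acts on $W$ as $-1$. It is central in $\Gal(L/K)$. In $\cO=\Z_p[\mu_p]$ choose a uniformiser $\varpi$ on which $\Delta$ acts through $\omega$, and let $\zeta\in\mu_p$ satisfy $\zeta\equiv1+\varpi\pmod{\varpi^2}$. We use $\zeta$ to view the Weil pairing as a map $e:W\times W\to\F_p$.

For a $\Z_p[G_K]$-module $N$ and a place $\ell$ of $K$, put
$$
H(N)=H^1(F,N),\qquad H_\ell(N)=\bigoplus_{v|\ell}H^1(F_v,N),
$$
and let $H^S(N)\subset H(N)$ consist of the classes unramified outside $S$. These groups are graded by $\Z/(p-1)\Z$, the part of \emph{degree} $i$ being the $\omega^i$-eigenspace of $\Delta$. This part is $H^1(K,N\otimes\omega^{-i})$ globally and $H^1(K_\ell,N\otimes\omega^{-i})$ locally. Local duality gives a perfect, symmetric, $\Delta$-invariant pairing $\langle\,,\rangle_\ell$ on $H_\ell(W)$. A subspace is \emph{Lagrangian} if it is its own annihilator.

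Let $\Sigma$ be a finite set of places of $K$ that contains the infinite places, those above $p$ and those of bad reduction, and for which the ring of $\Sigma$-integers is principal. Because of $\iota$, restriction $H(W)\to\Hom(G_L,W)$ is injective. So each non-zero class in the finite group $H^\Sigma(W)$ is locally non-trivial at some prime. After adding these primes to $\Sigma$, the map
$$
H^\Sigma(W)\lar H_\Sigma:=\bigoplus_{\ell\in\Sigma}H_\ell(W)
$$
is injective, since a class in the kernel is unramified at the new primes. By Poitou--Tate duality its image is Lagrangian. As $p$ is odd and prime to $|\Delta|$, the image has a $\Delta$-stable Lagrangian complement $\Lambda\subset H_\Sigma$, which we fix.

Call $\ell\notin\Sigma$ \emph{silent} if its Frobenius in $\Gal(L/K)$ is $\iota$. Then $W$ has no cohomology over $F_v$ for $v|\ell$. Hence $H_\ell(N)=0$ for every torsion module $N$ whose composition factors over $F$ are all isomorphic to $W$.

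Choose Kummer cocycles $\chi_m:G_K\to\mu_p$, multiplicatively in $m\in K^*/K^{*p}$, and put
$$
A_m=T_pA\otimes\bigl(\cO[1/p]/\varpi\cO\bigr),\qquad g(x\otimes f)=gx\otimes\chi_m(g)\,g(f).
$$
Thus $A_m[\varpi]=W$. Let $\Sel(A_m)\subset H(A_m)$ be the Bloch--Kato Selmer group \cite{BK}. Its local conditions $\cL_\ell(m)\subset H_\ell(A_m)$ are divisible, and are zero unless $\ell|p$. With the above action, $\cO[1/p]$ is the permutation representation on the roots of $x^p-m$ modulo the trivial representation. So for $m\neq1$, Shapiro's lemma and Galois descent give
$$
r(m)=\corank_{\cO}\Sel(A_m).
$$
Let $U_\ell(m)\subset H_\ell(W)$ be the preimage of $\cL_\ell(m)$. It depends only on the class of $m$ in $K_\ell^*/K_\ell^{*p}$. Since $H^0(F,W)=0$,
$$
\Sel(m):=\Sel(A_m)[\varpi]=\{x\in H(W): x_\ell\in U_\ell(m)\text{ for all }\ell\}.
$$
The following lemma is essentially due to Mazur and Rubin \cite{MR1}.

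\begin{lemma}\label{local}
The space $U_\ell(m)$ is Lagrangian. For $\ell\notin\Sigma$ it is the unramified subgroup if $p\mid\ord_\ell m$, and contains no non-zero unramified class otherwise.
\end{lemma}

\begin{proof}
The Cartier dual of $A_m$ is the Tate module of $A_{1/m}$, and the Bloch--Kato conditions on the two are exact annihilators (\cite{BK}, Prop.~3.8). Hence $U_\ell(m)^\perp=U_\ell(1/m)$. The automorphism $\zeta\mapsto\zeta^{-1}$ of $\cO$ gives an isomorphism $A_m\iso A_{1/m}$ that is the identity on $W$, so $U_\ell(1/m)=U_\ell(m)$.

For $\ell\notin\Sigma$ and $v|\ell$, the classes in question are those of the $W$-valued cocycles $g\mapsto gt-t$ on $G_{F_v}$ with $t\in A_m$. If $p\mid\ord_\ell m$, these are unramified, and the unramified subgroup is also Lagrangian. Otherwise some element of inertia acts on $A_m$ as $\zeta$. If the cocycle is unramified, this forces $t\in W$, so its class is zero.
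\end{proof}

\step{Step 2. A symbol.}
A \emph{marked prime} is a prime of $K$ together with a place of $\bar K$ above it. We mark the primes in $\Sigma$ once and for all. For a marked prime $\ell\notin\Sigma$, let $\varphi_\ell\in G_K$ be a Frobenius element, $\sigma_\ell$ its image in $\Gal(L/K)$, and $\tau_\ell$ an element of inertia that multiplies the $p$-th roots of a uniformiser by $\zeta$. The \emph{residue} $x\mapsto x(\tau_\ell)$, taken degree by degree, identifies the quotient of $H_\ell(W)$ by its unramified subgroup with the graded space $D(\sigma_\ell)$, where
$$
D(\sigma)=\bigoplus_i\>\{u\in W:\sigma u=\omega(\sigma)^{i+1}u\}.
$$
If $x,z\in H_\ell(W)$ have opposite degrees and $x$ is unramified, then the formula for the tame symbol reads
\begin{equation}\label{tame}
\langle x,z\rangle_\ell=\pm\, e\bigl(x(\varphi_\ell),z(\tau_\ell)\bigr),
\end{equation}
with a universal sign. The residue of a global class at $\Sigma$ will mean its image in $D_0=H_\Sigma/\Lambda$.

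Let $S\supset\Sigma$ be a finite set of marked places. Let $\mathcal X\subset K^*/K^{*p}$ be a finite subgroup whose elements are local $p$-th powers at $S$ and have valuation divisible by $p$ at every non-silent prime. Put $\Gamma=\Hom(\mathcal X,\mu_p)$, and define a cocycle $\Psi:G_K\to\Gamma$ by $\Psi(g)(y)=\chi_y(g)$. We let $G_K$ act on any $\Gamma\rtimes\Delta$-module $P$ through $g\mapsto(\Psi(g),g|_F)$.

On the decomposition group of $\ell\in S$ we have $\Psi(g)=\gamma_\ell/g(\gamma_\ell)$ for some $\gamma_\ell\in\Gamma$. If $\mu_p\subset K_\ell$ we take $\gamma_\ell=1$, and otherwise $\gamma_\ell$ is unique. Multiplication by $\gamma_\ell^{-1}$ removes the twist by $\Psi$. For $P$ killed by $p$ this gives an identification
\begin{equation}\label{triv}
H_\ell(W\otimes P)=H_\ell(W)\otimes P,
\end{equation}
which respects $\Gamma$ and $\Delta$ and is functorial in $P$. We use it without further mention.

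\begin{lemma}\label{residue}
Let $V_S=D_0\oplus\bigoplus_{\ell\in S\setminus\Sigma}D(\sigma_\ell)$. For every finite $\F_p[\Gamma\rtimes\Delta]$-module $P$, the residues give an isomorphism $H^S(W\otimes P)\to V_S\otimes P$.
\end{lemma}

\begin{proof}
By \eqref{triv} and the vanishing of $H^0(F,W)$, the kernel is a left exact functor of $P$. If $P$ is simple, then it is one-dimensional and $\Gamma$ acts trivially, so the kernel is zero by the choice of $\Lambda$. Hence it is always zero. The Cartier dual of $W\otimes P$ is $W\otimes P^\vee$. Since $\Lambda$ and the unramified subgroups are Lagrangian and the silent primes contribute nothing, Poitou--Tate duality shows that the cokernel for $P$ is dual to the kernel for $P^\vee$.
\end{proof}

In particular $H^S(W)=V_S$. If $P$ is an $\F_p[\Gamma]$-algebra and $x\in V_S$, write $\hat x\in H^S(W\otimes P)$ for the class with residues $x\otimes1$. For $P=\F_p[\Gamma]$ we get a $\Delta$-equivariant pairing
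$$
\bar M: V_S\times\bigoplus_{\ell\in S}H_\ell(W)\lar\F_p[\Gamma],\qquad \bar M(x,z)=\sum_{\ell\in S}\langle\hat x_\ell,z_\ell\rangle_\ell .
$$
Now let $h\ge1$ and ${\bf y}=(y_1,\dots,y_h)\in\mathcal X^h$, and write $\gamma(y_j)=\zeta^{k_j(\gamma)}$ for $\gamma\in\Gamma$. Put
$$
R=\F_p[\epsilon_1,\dots,\epsilon_h]/(\epsilon_1^2,\dots,\epsilon_h^2),
$$
with $\Delta$ acting on each $\epsilon_j$ through $\omega$. This is an $\F_p[\Gamma]$-algebra via $\gamma\mapsto\prod_j(1+k_j(\gamma)\epsilon_j)$. Let $\tp:R\to\F_p$ be the coefficient of $\epsilon_1\cdots\epsilon_h$. For $x,z\in V_S$, take $\hat x$ with coefficients in $R$ and define
$$
[x,z]_{\bf y}=\sum_{\ell\in S}\langle\tp\hat x_\ell,z_\ell\rangle_\ell\in\F_p .
$$
By functoriality, this is the image of $\bar M(x,z)$ under the linear map $\gamma\mapsto\prod_jk_j(\gamma)$. In particular it is multilinear in $y_1,\dots,y_h$.

\begin{lemma}\label{symbol}
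\leavevmode
\begin{itemize}
\item[(i)] If each of $x,z$ lies in a single summand $D_0$ or $D(\sigma_\ell)$ of $V_S$, then $[x,z]_{\bf y}$ does not depend on $\mathcal X$ or on the other marked primes of $S\setminus\Sigma$.
\item[(ii)] Let $a\ne b$ be in $S\setminus\Sigma$, and let $x\in D(\sigma_b)$ and $z\in D(\sigma_a)$ be homogeneous, with degrees adding up to $h$. Then
$$
[x,z]_{\bf y}=\pm\,e\bigl(\tp\gamma_a^{-1}\hat x(\varphi_a),\,z\bigr)
\qquad\text{and}\qquad [z,x]_{\bf y}=-(-1)^h[x,z]_{\bf y}.
$$
\end{itemize}
\end{lemma}

\begin{proof}
The classes $\hat x$ and $z$ do not change when primes at which they have no residue are removed from $S\setminus\Sigma$, and unramified classes pair trivially. This gives (i).

In (ii), the places in $\Sigma$ together contribute nothing because $\Lambda$ is isotropic. At $b$, both $\tp\hat x_b$ and $z_b$ are unramified. Only $a$ is left, and \eqref{tame} gives the first formula. For the second, let $u\mapsto\bar u$ be the involution $\epsilon_j\mapsto-\epsilon_j$ of $R$. It inverts the image of $\Gamma$, so the pairing $(t\otimes u,t'\otimes u')\mapsto e(t,t')\tp(u\bar u')$ on $W\otimes R$ is $G_F$-invariant and compatible with \eqref{triv}. The local invariants of $\hat x\cup\hat z$ add up to zero. Again $\Sigma$ contributes nothing, while $a$ contributes $[x,z]_{\bf y}$ and $b$ contributes $(-1)^h[z,x]_{\bf y}$.
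\end{proof}

\step{Step 3. A matrix that bounds the rank.}
Keep $S$ and $\mathcal X$. Let $m_0\notin\mathcal X$ be a class whose valuation is divisible by $p$ at all non-silent primes outside $S$. Put $V=V_S$ and $U=\bigoplus_{\ell\in S}U_\ell(m_0)$. Both are Lagrangian subspaces of $\bigoplus_{\ell\in S}H_\ell(W)$, so they have the same dimension. Choose homogeneous bases for them, and view $\bar M|_{V\times U}$ as a square matrix over $\F_p[\Gamma]$. Each $y\in\mathcal X$ gives a $\Delta$-equivariant homomorphism $y:\cO[\Gamma]\to\cO$, $\gamma\mapsto\gamma(y)$.

\begin{lemma}\label{matrix}
The matrix $\bar M$ has a $\Delta$-equivariant lift $M$ over $\cO[\Gamma]$ such that
$$
r(m_0y)\le\corank y(M)\qquad\text{for all }y\in\mathcal X.
$$
\end{lemma}

\begin{proof}
Let $\cA=A_{m_0}\otimes_\cO\cO[\Gamma]$. As in \eqref{triv}, $H_\ell(\cA)=H_\ell(A_{m_0})\otimes_\cO\cO[\Gamma]$ for $\ell\in S$. Let $\cS\subset H^S(\cA)$ be the submodule cut out by the local conditions $\cL_\ell(m_0)\otimes_\cO\cO[\Gamma]$, $\ell\in S$. We have $\cA[\varpi]=W\otimes\F_p[\Gamma]$ and $H^0(F,\cA)=0$, so by Lemmas \ref{local} and \ref{residue},
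$$
\cS[\varpi]=\ker\bigl(\bar M:V\otimes\F_p[\Gamma]\to U^\vee\otimes\F_p[\Gamma]\bigr).
$$
The $\cO[\Gamma]$-module $\cI=(\cO[1/p]/\varpi\cO)\otimes_\cO\cO[\Gamma]$ is injective, has endomorphism ring $\cO[\Gamma]$, and satisfies $\cI[\varpi]=\F_p[\Gamma]$. Lift $V$ and $U^\vee$ to graded free $\Z_p$-modules $\tilde V$ and $\tilde U^\vee$.

By injectivity, the inclusion of $\cS[\varpi]$ in $V\otimes\F_p[\Gamma]$ extends to an $\cO[\Gamma]$-linear map $\cS\to\tilde V\otimes\cI$, and averaging makes this map $\Delta$-equivariant. It is injective on $\varpi$-torsion, hence injective, and we regard it as an inclusion. Then $\cS\cap(V\otimes\F_p[\Gamma])=\ker\bar M$. So there is a map
$$
\cS+V\otimes\F_p[\Gamma]\lar\tilde U^\vee\otimes\cI
$$
that is zero on the first term and $\bar M$ on the second. Extend it to $\tilde V\otimes\cI$ and average again. The result is an equivariant matrix $M$ over $\cO[\Gamma]$ that lifts $\bar M$ and kills $\cS$.

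For $y\in\mathcal X$, multiplication by $\sum_\gamma\gamma(y)^{-1}\gamma$ is a $G_F$-embedding $A_{m_0y}\to\cA$. Its cokernel has no invariants, so it embeds $\Sel(A_{m_0y})$ in the part of $\cS$ killed by the ideal $\ker y$. Finally $\cI[\ker y]\iso\cO[1/p]/\cO$, and $M$ acts on $\tilde V\otimes\cI[\ker y]$ as $y(M)$.
\end{proof}

\step{Step 4. Boxes.}
Fix $s\ge1$ and put $k=s(p-1)$. From now on constants may depend on $A$, $K$, $p$ and $s$. Let $X$ be large, and put
$$
\lambda=\log\log X,\qquad Y=\exp(\lambda^5).
$$
A prime is \emph{large} if its norm exceeds $Y$. Cut $(Y,\infty)$ into consecutive intervals of the form $(x,(1+1/\lambda)x]$. For each $\ell\notin\Sigma$ fix a generator $\pi_\ell$ of $\ell$ in the ring of $\Sigma$-integers. By the primes of a class $m$ we mean those $\ell\notin\Sigma$ with $p\nmid\ord_\ell m$.

A \emph{box} is given by a class $n$ with no large primes, distinct intervals $I_1,\dots,I_w$ and elements $\sigma_1,\dots,\sigma_w\in\Gal(L/K)$. It consists of the classes
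$$
m=n\,\pi_{\ell_1}\cdots\pi_{\ell_w},\qquad \Nm\ell_t\in I_t,\quad \Frob_{\ell_t}\text{ conjugate to }\sigma_t .
$$
We call the indices $t$ \emph{positions}. Two boxes are equal or disjoint. A box is \emph{good} if it contains a class with $\|m\|\le X$, the class $n$ has at most $\sqrt\lambda$ primes, $w\le2\lambda$, and each of $1$ and $\iota$ occurs at least $\lambda/(2[L:K])$ times among the $\sigma_t$.

Since $(1+1/\lambda)^{2\lambda}$ is bounded, the good boxes contain $O(X)$ classes in total, with a constant independent of $s$. They contain all but $O(X/\lambda^3)$ of the classes with $\|m\|\le X$. Indeed, each ideal comes from boundedly many classes. The number of ideals of norm at most $X$ that are divisible by a product of two primes (equal or not) from one interval is $O(X/\log Y)$. The conditions on the numbers of prime factors fail for $O(X\exp(-c\sqrt\lambda))$ ideals, for some $c>0$, by the usual upper bound for the mean of $z^{\nu}$, where $z>0$ is fixed and $\nu$ counts the prime factors in a given set.

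We make a good box into a probability space. Choose the $\ell_t$ independently and uniformly, and then mark $\ell_t$ uniformly (for the Haar measure) among the places with $\sigma_{\ell_t}=\sigma_t$. The primes of $n$ get arbitrary fixed marks. By the Chebotarev theorem for $L/K$, any given prime $\ell$ occurs with probability at most $(\Nm\ell)^{-1/2}$.

\begin{lemma}\label{cheb}
For every $d$ there is $c>0$ and, for large $X$, a set $\cB$ of squarefree ideals prime to $\Sigma$ with the following properties.
\begin{itemize}
\item[(i)] All ideals in $\cB$ have norm greater than $\lambda^5$, and $O(B^{1/4})$ of them have norm at most $B$.
\item[(ii)] Let $N/K$ be a Galois extension of degree at most $d$ containing $L$. Suppose it is unramified outside $\Sigma$ and a squarefree ideal of norm at most $X^d$ with no divisor in $\cB$. Then at every position $t$ of a good box, $\varphi_{\ell_t}$ is equidistributed among the elements of $\Gal(N/K)$ above $\sigma_t$, with error $O(\exp(-c\lambda^{5/2}))$.
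\end{itemize}
\end{lemma}

\begin{proof}
We use the following theorem of Lemke Oliver and Smith (\cite{LS}, Thm.~1.9). Given $K$, $d$ and $0<\delta<1$, there are $c_1,C>0$ such that all but $O(D^{2\delta})$ of the non-trivial Galois extensions $N'/K$ of degree at most $d$ and absolute discriminant $D_{N'}\le D$ satisfy
\begin{equation}\label{pnt}
\sum_{\Nm\ell\le x}\theta(\Frob_\ell)\ll x\exp(-c_1\sqrt{\log x})
\end{equation}
for all faithful irreducible characters $\theta$ of $\Gal(N'/K)$ and all $x\ge(\log D_{N'})^C$.

If $\fq$ is the product of the primes outside $\Sigma$ that ramify in $N'$, then $D_{N'}\ll(\Nm\fq)^d$. Take $\delta=1/(8d)$, and let $\cB$ consist of those $\fq$ that come from an exceptional $N'$ and have norm greater than $\lambda^5$. This gives (i). If $\Nm\fq\le\lambda^5=\log Y$, then \eqref{pnt} holds for $x\ge Y$ without exception, after decreasing $c_1$. This is the Siegel--Walfisz range of the effective Chebotarev theorem \cite{LO}, with Siegel's bound for the exceptional zero.

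Every non-trivial irreducible character of $\Gal(N/K)$ is faithful for some subextension $N'$, and $Y$ exceeds every fixed power of $\log X$. So all of them satisfy \eqref{pnt} for $x\ge Y$. Applying this at both ends of $I_t$ gives (ii).
\end{proof}

Fix $d$ large enough for the fields that occur below, whose degrees are bounded in terms of $A$, $p$ and $k$. Call a subspace of $H(W)$ \emph{spread} if each of its non-zero elements is ramified at two or more large primes.

\begin{lemma}\label{spread}
The space $\Sel(m)$ is spread for all but $O(X/\lambda^3)$ of the classes in good boxes.
\end{lemma}

\begin{proof}
Discard those $m$ for which the product of the primes of $m$ has a divisor in $\cB$. There are $O(X\sum_{\fq\in\cB}1/\Nm\fq)=O(X/\lambda^3)$ of them. Since $\Sel(m)$ is graded, it suffices to consider its homogeneous elements.

In a good box, fix a position $a$ and a prime $\ell_a$ such that no product of primes of $n\pi_{\ell_a}$ lies in $\cB$. By Lemma \ref{residue} there are $\exp(O(\sqrt\lambda))$ homogeneous classes $x\ne0$ that are unramified outside $\Sigma$ and these primes. Each cuts out an extension $N/L$ of degree at least $p$, which is Galois over $K$. If $x\in\Sel(m)$, then $x$ is locally trivial at every $\ell_t$ with $t\ne a$, by Lemma \ref{local}. So $\ell_t$ splits completely in $N$ whenever $t\ne a$ and $\sigma_t=1$. These are independent events, each of probability at most $1/2$ by Lemma \ref{cheb}. Summing over $a$ and $x$, the probability of failure is at most $2\lambda\exp(O(\sqrt\lambda))\,2^{-\lambda/(2[L:K])}=O(\lambda^{-3})$.
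\end{proof}

\step{Step 5. Equidistribution.}
Fix a good box, numbered so that $\sigma_1=\dots=\sigma_k=\iota$. Let $S$ consist of $\Sigma$, the primes of $n$ and the marked primes $\ell_{k+1},\dots,\ell_w$. The graded space $V=V_S$ is the same throughout the box. It has dimension $O(\lambda)$ and contains $\Sel(m)$. Being spread is a property of a subspace of $V$: each non-zero vector must have a non-zero component in $D(\sigma_t)$ for at least two positions $t>k$. Fix a homogeneous basis of $V$.

For $j\le k$, the \emph{colour} $\kappa_j$ of $\ell_j$ records the class of $\pi_{\ell_j}$ in $K_\ell^*/K_\ell^{*p}$ for each $\ell\in\Sigma$, and the value $\chi_{\pi_{\ell_j}}(\varphi_\ell)\in\mu_p$ for each $\ell\in S\setminus\Sigma$ with $\mu_p\subset K_\ell$. There are $\exp(O(\lambda))$ possible colours. For each choice of the marked set $S$, each $j\le k$ and each colour that occurs at position $j$, choose a reference prime $\ell_j^0$ of that colour at that position. Then
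$$
m=m_0\,y_1\cdots y_k,\qquad y_j=\pi_{\ell_j}/\pi_{\ell_j^0},
$$
where each $y_j$ is a local $p$-th power at $S$, and $m_0$ depends only on $S$ and the colours.

Given $S$ and the colours, let $\mathcal X$ be generated by all possible $y_j$, and choose a basis of $U$ and a matrix $M$ as in Lemma \ref{matrix}. The choices can be made to depend on the marks only through a finite extension of $K$. Put $M(m)=(y_1\cdots y_k)(M)$, and view it as a bilinear form over $\cO$.

For $h\ge1$ let $Z_h$ be the space of reductions modulo $\varpi$ of the vectors $\tilde x$ with $M(m)(\tilde x,\cdot)\equiv0\pmod{\varpi^h}$. Define $Z'_h$ in the same way on the right. Using such lifts, define
$$
B_h:Z_h\times Z'_h\lar\F_p,\qquad B_h(x,z)=\varpi^{-h}M(m)(\tilde x,\tilde z)\bmod\varpi .
$$
This does not depend on the lifts, and it vanishes if $x\in Z_{h+1}$ or $z\in Z'_{h+1}$. The spaces $Z_h$ and $Z'_h$ are graded and decrease with $h$. By the theory of elementary divisors and Lemma \ref{matrix},
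\begin{equation}\label{dims}
\dim Z_h=\dim Z'_h\ge r(m).
\end{equation}
Modulo $\varpi$, the form $M(m)$ is the pairing between the two Lagrangians $V$ and $U$. So $Z_1$ and $Z_1'$ are both equal to $V\cap U=\Sel(m)$, and we regard all $Z_h$ and $Z'_h$ as subspaces of $V$. Write $Z_{h,i}$ and $Z'_{h,i}$ for their parts of degree $i$. We extend $B_h$ and $[\,,]_{\bf y}$ linearly to tensors, and fix a non-trivial additive character $\psi$ of $\F_p$.

\begin{proposition}\label{equi}
Let $1\le h\le k$ and $i+i'\equiv h\pmod{p-1}$. Let $T\subset V$ be spread, let $Z,Z'\subset T$ be subspaces of degrees $i$ and $i'$, and let $\cE$ be the event
$$
\Sel(m)=T,\qquad Z_{h,i}=Z,\qquad Z'_{h,i'}=Z' .
$$
If $\xi\in Z\otimes Z'$ is not a symmetric tensor in $V\otimes V$ and $X$ is large, then
$$
\bigl|\EE\bigl[1_\cE\,\psi(B_h(\xi))\bigr]\bigr|\le\exp(-\lambda^{9/4}).
$$
\end{proposition}

\begin{proof}
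Let $\xi^\flat=\xi-(-1)^h\xi^{\rm t}\in T\otimes T$, where $\xi^{\rm t}$ is the transpose. Then $\xi^\flat\ne0$: if $i\ne i'$ the two terms have different bidegrees, and if $i=i'$ then $h$ is even. As $T$ is spread, the linear forms on the spaces $D(\sigma_t)$, $t>k$, span the dual of $T$. So for some position $b$, contracting the first factor of $\xi^\flat$ with a linear form on $D(\sigma_b)$ gives a non-zero vector of $T$. This vector has a non-zero component at a position $a\ne b$. Thus the component $\xi^\flat_{ba}\in D(\sigma_b)\otimes D(\sigma_a)$ is not zero. We prove the bound with everything fixed except $h+2$ variables: the primes $\ell_1,\dots,\ell_h$ and the marked primes $\ell_a$, $\ell_b$.

\smallskip
\emph{Separating the symbol.}
Write $M=\sum_\gamma M_\gamma\gamma$. Then $M(m)=\sum_{J\subset\{1,\dots,h\}}M_J$, where
$$
M_J=\sum_{\gamma\in\Gamma}M_\gamma\prod_{j\in J}\bigl(\gamma(y_j)-1\bigr)\prod_{h<j\le k}\gamma(y_j).
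$$
Since $\gamma(y_j)-1\equiv k_j(\gamma)\varpi\pmod{\varpi^2}$, the term with $J=\{1,\dots,h\}$ is divisible by $\varpi^h$. The quotient reduces on $\Sel(m)\times\Sel(m)$ to $[\,,]_{\bf y}$, with ${\bf y}=(y_1,\dots,y_h)$. Consider the following data:
\begin{itemize}
\item[(1)] the colours $\kappa_1,\dots,\kappa_k$;
\item[(2)] the subspace $\Sel(m)\subset V$ and its embedding in $U$, in the chosen bases;
\item[(3)] the matrices $M_J\bmod\varpi^{h+1}$ for the proper subsets $J$.
\end{itemize}
They take $\exp(O(\lambda^2))$ values. They determine $M(m)\bmod\varpi^h$, and hence whether $\cE$ holds. On $\cE$ they also determine $B_h(\xi)-[\xi]_{\bf y}$.

Once the colours are prescribed, (2) is a function of $(\ell_a,\ell_b)$, and $M_J$ is a function of $\ell_a$, $\ell_b$ and the $\ell_j$ with $j\in J$. Whether the fixed primes $\ell_{h+1},\dots,\ell_k$ have the prescribed colours also depends only on $(\ell_a,\ell_b)$. So our expectation is bounded by a sum of $\exp(O(\lambda^2))$ terms $|\EE[fg_1\cdots g_h]|$, where $g_j$ is a $\{0,1\}$-valued function that does not depend on $\ell_j$, and
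$$
f=1_{\{\ell_j\text{ has colour }\kappa_j\text{ for all }j\le h\}}\cdot\psi([\xi]_{\bf y}).
$$
It suffices to show that each term is $O(\exp(-c'\lambda^{5/2}))$ for some $c'>0$.

\smallskip
\emph{Cauchy--Schwarz.}
Take an independent copy $\ell'_t$ of each of the $h+2$ variables. One application of the Cauchy--Schwarz inequality for each variable gives Gowers' box inequality
\begin{equation}\label{box}
|\EE[fg_1\cdots g_h]|^{2^{h+2}}\le\EE\prod f^{\pm}.
\end{equation}
Here the product is over the $2^{h+2}$ ways of priming some of the variables, and $f^\pm$ is $f$ or $\bar f$ according as an even or odd number of them are primed.

The product vanishes unless all the colour conditions hold. When they do, each $y_j^*=\pi_{\ell_j}/\pi_{\ell'_j}$ is a local $p$-th power on all four versions of $S$. By multilinearity, the alternating sum of $[\xi]_{\bf y}$ over the first $h$ variables is $[\xi]_{{\bf y}^*}$, so the reference primes drop out. By Lemma \ref{symbol}(i), the alternating sum over the other two variables kills all components of $\xi$ except $\xi_{ba}$ and $\xi_{ab}$. By Lemma \ref{symbol}(ii), these two add up to $[\xi^\flat_{ba}]_{{\bf y}^*}$.

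Write $\xi^\flat_{ba}=\sum_\nu x_\nu\otimes z_\nu$, with $x_\nu$ of degree $i_\nu$ and $z_\nu$ of degree $h-i_\nu$. From now on let $\Gamma$, $\Psi$ and $R$ be those attached to ${\bf y}^*$ and the group it generates. Let $\hat x_\nu$ and $\hat x'_\nu$ be cocycles $G_K\to W\otimes\omega^{-i_\nu}\otimes R$ for the classes whose only non-zero residue is $x_\nu\otimes1$, at $\ell_b$ and at $\ell'_b$ respectively. They do not depend on $\ell_a$. The right-hand side of \eqref{box} is now the expectation, over the tuples $(\ell_b,\ell'_b,\ell_1,\ell'_1,\dots,\ell_h,\ell'_h)$, of a quantity that is zero if a colour condition away from position $a$ fails, and is otherwise $|\EE_{\ell_a}\Phi|^2$ with
$$
\Phi=1_{\{\text{the colour conditions at }\ell_a\text{ hold}\}}\cdot
\psi\Bigl(\pm\sum_\nu e\bigl(\tp\gamma_{\ell_a}^{-1}(\hat x_\nu-\hat x'_\nu)(\varphi_{\ell_a}),\,z_\nu\bigr)\Bigr).
$$
Discard the tuples in which two of the $2h+2$ underlying primes coincide, or in which their product has a divisor in $\cB$. These have probability
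$$
\ll Y^{-1/2}+\sum_{\fq\in\cB,\ \Nm\fq>Y}(\Nm\fq)^{-1/2}\ll Y^{-1/4}.
$$

\smallskip
\emph{Oscillation.}
Fix one of the remaining tuples. Let $L'$ be obtained from $L$ by adjoining the $p$-th roots of the $\pi_{\ell_j}$ and $\pi_{\ell'_j}$ for $j\le h$, and let $N\supset L'$ be the field cut out by the $\hat x_\nu$ and $\hat x'_\nu$. It has bounded degree, and is unramified outside $\Sigma$ and the $2h+2$ primes. The colour conditions at $\ell_a$ and the element $\gamma_{\ell_a}$ depend only on $\varphi_{\ell_a}|_{L'}$, and $\Phi$ is a function of $\varphi_{\ell_a}|_N$. By Lemma \ref{cheb}, it remains to show that $\Phi$ sums to zero on every coset of $\Gal(N/L')$ above $\sigma_a$.

Take a coset on which the colour conditions hold. For $\varphi$ in this coset and $g\in\Gal(N/L')$ we have $\Phi(g\varphi)=\psi(\pm\eta(g))\Phi(\varphi)$, where $\eta$ is the homomorphism
$$
\eta(g)=\sum_\nu e\bigl(\tp\gamma_{\ell_a}^{-1}(\hat x_\nu-\hat x'_\nu)(g),\,z_\nu\bigr).
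$$
We must show that $\eta\ne0$. Take $g=\rho\,\tau_{\ell_b}\rho^{-1}$ with $\rho\in G_K$. This fixes $L'$, and
$$
\hat x'_\nu(g)=0,\qquad \hat x_\nu(g)=\omega(\rho)^{-i_\nu}\rho x_\nu\otimes\Psi(\rho)\,\rho(\gamma_{\ell_b}).
$$
The $y_j^*$ are independent modulo $L^{*p}$, as their valuations at the $\ell_j$ show. So $\Psi$ maps $G_L$ onto $\Gamma=\mu_p^h$. Without changing $\rho|_L$, we can therefore arrange that $\gamma_{\ell_a}^{-1}\Psi(\rho)\rho(\gamma_{\ell_b})$ maps to $\prod_j(1+\epsilon_j)$ in $R$. Then
$$
\eta(g)=\sum_\nu e\bigl(\omega(\rho)^{-i_\nu}\rho x_\nu,\,z_\nu\bigr).
$$
By (H) and Schur's lemma, the $p-1$ modules $W\otimes\omega^{-j}$ are absolutely irreducible and pairwise non-isomorphic. So the elements $(\omega(\rho)^{-j}\rho)_j$ span $\bigoplus_j\End W$, by Burnside's theorem. As $\xi^\flat_{ba}\ne0$, some $\rho$ gives $\eta(g)\ne0$.
\end{proof}

\step{Step 6. End of the proof of Theorem \ref{main}.}
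Fix a good box and two degrees $i,i'$. If $\Sel(m)$ is spread, let $N_h=N_h^{i,i'}$ be the number of linearly independent pairs $(x,z)\in Z_{h,i}\times Z'_{h,i'}$. Otherwise put $N_h=0$. Then $N_h$ is non-increasing in $h$. We claim that for $1\le h\le k$ with $h\equiv i+i'\pmod{p-1}$,
\begin{equation}\label{drop}
\EE N_{h+1}\le\min\bigl(p^3,\>p^{-1}\EE N_h\bigr)+o(1),
\end{equation}
uniformly in the box.

Let $\cE$ be an event as in Proposition \ref{equi}, and let $(x,z)\in Z\times Z'$ be linearly independent. If this pair is counted by $N_{h+1}$, then $B_h$ vanishes on $x\otimes Z'+Z\otimes z$. For any subspace $\Xi$ of this space, orthogonality of characters and the proposition give
$$
\PP(\cE\text{ and }B_h|_\Xi=0)\le\frac{\#\{\xi\in\Xi\text{ symmetric}\}}{|\Xi|}\,\PP(\cE)+\exp(-\lambda^{9/4}).
$$
If $\Xi$ is the line through $x\otimes z$, the fraction is $1/p$. If $\Xi$ is the whole space, then $|\Xi|=|Z||Z'|/p$. In a basis of $V$ that starts with $x,z$, its elements are matrices supported on the first row and the second column, so the symmetric ones are combinations of $x\otimes x$ and $z\otimes z$. The fraction is then at most $p^3/(|Z||Z'|)$. Now sum over the pairs $(x,z)$ and the triples $(T,Z,Z')$. There are $\exp(O(\lambda^2))$ terms, so the errors add up to $o(1)$, and \eqref{drop} follows.

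There are $s$ values of $h$ to which \eqref{drop} applies, so $\EE N_{k+1}\le p^{4-s}+o(1)$. Suppose that $\Sel(m)$ is spread and $r(m)\ge2$. By \eqref{dims} there is a non-zero homogeneous $z\in Z'_{k+1}$, and a homogeneous basis of $Z_{k+1}$ contains at least $r(m)-1$ vectors not proportional to $z$. Hence
$$
r(m)\le2\sum_{i,i'}N_{k+1}^{i,i'}.
$$
Summing over the good boxes, these $m$ contribute at most $Cp^{-s}X+o(X)$ to the sum in the theorem, with $C$ independent of $s$.

By Step 4 and Lemma \ref{spread}, only $O(X/\lambda^3)$ classes with $\|m\|\le X$ lie in no good box or fail to have $\Sel(m)$ spread. For every $m$ we have $r(m)\le\dim\Sel(m)\ll1+\nu(m)$, where $\nu(m)$ is the number of primes of $m$, and $\sum_{\|m\|\le X}\nu(m)^2\ll X\lambda^2$. By Cauchy--Schwarz, these classes contribute $O(X/\sqrt\lambda)$. Since $s$ was arbitrary, the theorem follows. \qed

\begin{corollary}\label{cor}
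Let $E/\Q$ be an elliptic curve and $p$ an odd prime such that $E[p]$ is absolutely irreducible over $\Q(\mu_p)$. For $100\%$ of the $p$-th power free integers $m>1$, the following holds.
\begin{itemize}
\item[(a)] If $E$ has the same root number over $\Q(\sqrt[p]m)$ as over $\Q$, then $r(m)=0$ and $E(\Q(\sqrt[p]m))=E(\Q)$.
\item[(b)] If the root numbers differ, then $r(m)=1$. So the Mordell--Weil rank goes up by exactly one, provided that $\sha(E/\Q(\sqrt[p]m))[p^\infty]$ is finite.
\end{itemize}
The average of $r(m)$ is the density of the $m$ for which the root numbers differ.
\end{corollary}

\begin{proof}
By T.~and V.~Dokchitser (\cite{DD}, Thm.~1.10), the root number of $E$ over any subfield of $\Q(\mu_p,\sqrt[p]m)$ is $(-1)^{\rk_p}$. So $r(m)$ is odd exactly when the root numbers differ. This is a condition on the classes of $m$ at finitely many primes, so it has a density. Theorem \ref{main} now gives all the statements about ranks. Finally, only finitely many of the fields $\Q(\sqrt[p]m)$ contain a new point without the rank going up; see the first part of the proof of \cite{TD}, Thm.~1.
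\end{proof}

\begin{remark}
The closest earlier result is due to Keliher and Park \cite{KP}. For $S_3$-cubic extensions with a fixed quadratic resolvent, and under hypotheses on the resolvent and on $E[3]$, they show that the rank grows by at most one with probability at least $31.95\%$, in a non-standard ordering. Shnidman and Weiss \cite{SW} bound the average new rank over the fields $K(\sqrt[2n]{d})$, with $n$ a power of $3$, for curves with a $3$-isogeny. Smith's theorems \cite{Sm1} concern cyclic extensions. They do not apply here by passing to $K(\mu_p)$, where the characters $\chi_m$ form a set of density zero.

Boxes of twists, and the principle that an $h$-fold difference of a higher Cassels--Tate pairing is governed by Frobenius elements, come from \cite{Sm1}. Proposition \ref{equi} is an analogue in $h+2$ variables of the trilinear large sieve of Koymans and Smith \cite{KS1}. Silent primes were used by Mazur and Rubin \cite{MR2}, and treating all twists at once over a group ring is a standard device in Iwasawa theory.
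\end{remark}

\begin{remark}\label{unbounded}
Smith's method starts from a limiting distribution for the first Selmer group, and for $p\ge5$ the groups $\Sel(m)$ have none in general. Let $E/\Q$ have surjective mod $p$ representation. By the Greenberg--Wiles formula, the dimensions of the parts of $\Sel(m)$ of degrees $1$ and $-1$ differ by
$$
\sum_{\ell|m,\ \ell\notin\Sigma}\Bigl(\dim\ker(\Frob_\ell-\ell^2\,|\,W)-\dim\ker(\Frob_\ell-\ell\,|\,W)\Bigr)+O(1).
$$
For $p\ge5$ the summand is non-zero for a positive density of $\ell$. By the Erd\H os--Kac theorem, $\dim\Sel(m)$ therefore exceeds any given bound for almost all $m$. This mechanism is studied in general in \cite{KS2}.
\end{remark}

\begin{remark}
The proof gives upper bounds for Selmer ranks. It constructs no points and says nothing about analytic ranks, which is why the Mordell--Weil statement in Corollary \ref{cor}(b) is conditional. Hypothesis (H) excludes curves with a $p$-isogeny, such as the curve 19A3 of \cite{VD,TD} for $p=3$.
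\end{remark}

\begin{example}
Let $E=X_1(11)$ and $p=3$. As recorded in \cite{TD}, Example 4, the mod $3$ representation is surjective, $\rk_3(E/\Q(\mu_3))=0$, and for cube-free $m>1$ the root number of $E/\Q(\sqrt[3]m)$ is $-1$ exactly when $11|m$. The integers prime to $11$ have density $121/133$ among the cube-free ones. By Corollary \ref{cor},
$$
E(\Q(\sqrt[3]m))\iso\Z/5\Z
$$
for almost all of them, and the average of $\rk_3(E/\Q(\sqrt[3]m))$ over all cube-free $m$ is $12/133$. In particular, the infinitely many $m$ prime to $11$ that give positive rank (\cite{TD}, Lemma 5) form a set of density zero.

Over $F_m=\Q(\mu_3,\sqrt[3]m)$ we have $\rk_3(E/F_m)=2r(m)$. It is shown in \cite{TD} that if $m$ is prime to $11$ and has a prime factor that is anomalous for $E[3]$, then either $E(F_m)$ is infinite or $\sha(E/F_m)[3]\ne0$. The anomalous primes have positive density, so this applies to almost all $m$ prime to $11$. For almost all of them, then, the rank stays zero and $\sha(E/F_m)[3^\infty]$ is finite and non-trivial.
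\end{example}

\end{document}
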